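\documentclass[12pt,reqno]{amsart}
\usepackage{amsmath,amssymb}
\usepackage[colorlinks]{hyperref}

\newtheorem{keytheorem}{Theorem}
\renewcommand{\thekeytheorem}{\Alph{keytheorem}}
\newtheorem{keycorollary}[keytheorem]{Corollary}
\newtheorem{proposition}{Proposition}[section]
\newtheorem{lemma}[proposition]{Lemma}
\newtheorem*{questions}{Questions}
\newtheorem*{question}{Question}
\theoremstyle{definition}
\newtheorem{keyexample}{Example}
\newtheorem*{definition}{Definition}
\theoremstyle{remark}
\newtheorem*{remark}{Remark}
\newtheorem*{structure}{Structure of paper}
\newtheorem*{conventions}{Conventions}
\numberwithin{equation}{section}

\newcommand{\bC}{\mathbb{C}}
\newcommand{\bP}{\mathbb{P}}
\newcommand{\bZ}{\mathbb{Z}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\fm}{\mathfrak{m}}
\newcommand{\Lotimes}{\otimes^{\mathbf{L}}}
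\newcommand{\RGamma}{\mathbf{R}\Gamma}
\DeclareMathOperator{\HH}{HH}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\RHom}{\mathbf{R}Hom}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Perf}{Perf}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Tot}{Tot}
\DeclareMathOperator{\gldim}{gl.dim}

\begin{document}

\title[Fano varieties without geometric helices]{Fano varieties without geometric helices, and cones without noncommutative resolutions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
A geometric helix on a Fano variety yields a noncommutative crepant resolution of its anticanonical cone. We show that, in every dimension at least~$6$, there are smooth Fano varieties with full strong exceptional collections for which neither the helix nor the resolution exists. From dimension~$7$ on, the examples are projective bundles over projective space. Their cones are isolated Gorenstein singularities with a crepant resolution whose fibres are paved by affine spaces, and yet they carry no faithful module-finite algebra of finite global dimension, even after completion. The proof rests on a vanishing theorem: if the section ring of an ample line bundle~$L$ on a smooth projective variety carries such an algebra, then $H^q(\Omega^p\otimes L^k)=0$ for $q>p$ and $k\geq 0$. We also show that the least global dimension of an algebra derived equivalent to a Fano variety can exceed the dimension of the variety by an arbitrarily large amount.
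\end{abstract}

\maketitle

\section{Introduction}

Tilting theory replaces coherent sheaves on a variety by modules over a noncommutative algebra. For a smooth Fano variety~$Y$ of dimension~$d$, one may hope for such a description at two levels:
\begin{enumerate}
\item a full exceptional collection in the derived category of~$Y$, and
\item a collection of a particularly good kind, generating a \emph{geometric helix}, whose algebra then has global dimension exactly~$d$.
\end{enumerate}
The second of these leads to a third:
\begin{enumerate}
\setcounter{enumi}{2}
\item a \emph{noncommutative crepant resolution} (NCCR) of the anticanonical ring $R=\bigoplus_{k\geq0}H^0(Y,\omega_Y^{-k})$.
\end{enumerate}

Many Fano varieties fail~(1), because it forces the Hodge numbers $h^{p,q}$ to vanish for $p\neq q$. In the classical cases where (1) holds, it can be improved to (2) and~(3). For toric~$Y$, property~(3) is predicted by a conjecture of Van den Bergh \cite[Conjecture~3.7]{VdB2}. This suggests the following.

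\begin{questions}
Let $Y$ be a smooth Fano variety with a full exceptional collection.
\begin{enumerate}
\item[(i)] Does $Y$ have a geometric helix, or at least a derived equivalence with an algebra of global dimension~$\dim Y$?
\item[(ii)] Does the anticanonical ring of~$Y$ have an NCCR?
\end{enumerate}
\end{questions}

We prove that both answers are negative in every dimension $d\geq6$. No restriction is placed on the ranks of the objects in~(i), and the resolution in~(ii) is not assumed to be graded or to come from a tilting object.

\subsection{Background}

\subsubsection*{Geometric helices} A full exceptional collection $E_1,\dots,E_N$ on~$Y$ extends to an infinite sequence by the rule $E_{i+N}=E_i\otimes\omega_Y^{-1}$. This sequence is a geometric helix if
\[
\Hom(E_i,E_j[s])=0\qquad\text{for all $i<j$ and $s\neq0$.}
\]
Bondal and Polishchuk showed that the condition is automatic for a full collection of sheaves of length $d+1$~\cite{BP}. Bridgeland and Stern developed the theory for arbitrary length, and constructed geometric helices on all del Pezzo surfaces~\cite{BS}. The resulting algebras are basic examples of the $d$-representation infinite algebras of~\cite{HIO}.

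\subsubsection*{Noncommutative resolutions} Let $R$ be a normal Gorenstein domain. An NCCR of~$R$ is an algebra $\End_R(M)$, for a nonzero finitely generated reflexive module~$M$, which has finite global dimension and is maximal Cohen--Macaulay over~$R$. Van den Bergh introduced this notion, and constructed NCCRs for cones over del Pezzo surfaces~\cite{VdB1}. We will rule out a much larger class of algebras.

\begin{definition}
A \emph{weak resolution} of a noetherian domain~$R$ is an $R$-algebra of finite global dimension which, as an $R$-module, is finitely generated of positive rank.
\end{definition}

Besides NCCRs, this includes their twisted versions, and the noncommutative resolutions of~\cite{DITV}, for which crepancy is not required.

\subsection{Results}

\begin{keyexample}\label{ex general}
Take integers $n\geq4$ and $m\geq n-1$, and let $Y$ be any smooth divisor of bidegree $(n,1)$ in $\bP^n\times\bP^m$. Its dimension is $d=n+m-1$.
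\end{keyexample}

\begin{keyexample}\label{ex fermat}
As a special case, take the sevenfold
\[
Y=\{\,y_0x_0^4+y_1x_1^4+y_2x_2^4+y_3x_3^4+y_4x_4^4=0\,\}\subset\bP^4\times\bP^4.
\]
\end{keyexample}

\noindent Every $d\geq6$ occurs in Example~\ref{ex general}, already with $n=4$.

\subsubsection*{Helices} Our first theorem answers Question~(i).

\begin{keytheorem}[Sections~\ref{section collections} and~\ref{section algebras}]\label{theorem helix}
For $Y$ as in Example~\ref{ex general}, the following hold.
\begin{enumerate}
\item[(i)] The variety $Y$ is Fano, and has a full strong exceptional collection. If $m\geq n$, the collection consists of line bundles, and $Y$ is paved by affine spaces.
\item[(ii)] Every finite-dimensional algebra~$A$ derived equivalent to~$Y$ satisfies
\[
\gldim A\;\geq\;d+n-3\;>\;d.
\]
In particular, $Y$ has no geometric helix.
\end{enumerate}
\end{keytheorem}

\subsubsection*{Singularities} Our second theorem answers Question~(ii).

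\begin{keytheorem}[Section~\ref{section singularities}]\label{theorem nccr}
For $Y$ as in Example~\ref{ex general}, let $R$ be the anticanonical ring, and $\fm$ its homogeneous maximal ideal.
\begin{enumerate}
\item[(i)] The ring $R$ is Gorenstein, with an isolated rational singularity and finitely generated Grothendieck group~$G_0(R)$. It has a projective crepant resolution $X=\Tot\omega_Y$ with exceptional locus~$Y$.
\item[(ii)] None of the rings $R$, $R_\fm$ and $\widehat{R}_\fm$ has a weak resolution. In particular, none of them has an NCCR. Furthermore, $X$ has no tilting object.
\end{enumerate}
\end{keytheorem}

For $m\geq n$ we thus have a crepant resolution whose fibres are all paved by affine spaces, but no NCCR.

\subsubsection*{Vanishing} The obstruction behind Theorem~\ref{theorem nccr} applies to any normal affine variety.

\begin{keytheorem}[Section~\ref{section resolutions}]\label{theorem vanishing}
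Let $R$ be a normal domain of finite type over~$\bC$, and let $f\colon X\to\Spec R$ be a resolution which is an isomorphism over a dense open set~$U$. Let $R'$ be $R$ itself, or its localization or completion at a maximal ideal. If $R'$ has a weak resolution, then the restriction map
\[
H^q(X,\Omega_X^p)\otimes_RR'\longrightarrow H^q(U,\Omega_U^p)\otimes_RR'
\]
is zero for all $q>p$.
\end{keytheorem}

\begin{keycorollary}[Section~\ref{section cones}]\label{corollary cones}
Let $L$ be an ample line bundle on a smooth projective variety~$Y$ of positive dimension. Suppose that $\bigoplus_{k\geq0}H^0(Y,L^k)$, or its localization or completion at the vertex, has a weak resolution. Then
\begin{equation}\tag{$\ast$}\label{equation vanishing}
H^q(Y,\Omega_Y^p\otimes L^k)=0\qquad\text{for all $q>p$ and $k\geq0$.}
\end{equation}
\end{keycorollary}

\begin{remark}
We do not settle Van den Bergh's conjecture, since toric varieties satisfy~\eqref{equation vanishing} by Bott vanishing. Example~\ref{ex fermat} does show that the conjecture cannot be extended to anticanonical cones over projectivized toric vector bundles, or over Fano varieties with a torus action having finitely many fixed points. We also make no claim about the Questions in dimension below~$6$.
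\end{remark}

\subsection{Method of proof} An ordinary algebra has no Hochschild homology in negative degrees, whereas for a smooth variety these degrees contain the groups $H^q(\Omega^p)$ with $q>p$. A weak resolution~$\Lambda$ need not be derived equivalent to~$X$, so the two cannot be compared directly. Instead, taking $R'=R$ for simplicity, we construct functors
\[
\Perf X\xrightarrow{\ \Phi\ }\Perf\Lambda\xrightarrow{\ \Psi\ }\Perf U
\]
and argue as follows.
\begin{enumerate}
\item The composition $\Psi\Phi$ kills negative Hochschild homology, because it passes through~$\Lambda$.
\item It is isomorphic to restriction to~$U$, followed by tensor product with a complex of positive rank.
\item Such a tensor product acts invertibly on Hochschild homology.
\end{enumerate}
This gives Theorem~\ref{theorem vanishing}, and Corollary~\ref{corollary cones} follows by decomposing into weights. For Example~\ref{ex general} we then calculate that
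\[
H^{n-2}(Y,\Omega_Y^1\otimes\omega_Y^{-1})\neq0,
\]
which violates~\eqref{equation vanishing} when $n\geq4$. The same group appears in the Hochschild homology of~$Y$ with coefficients in the inverse Serre functor, and this gives the bound in Theorem~\ref{theorem helix}.

\subsection{Related work} Buchweitz and Hille used negative Hochschild homology to obstruct tilting objects~\cite{BH}. Step~(1) is their idea, and the last assertion of Theorem~\ref{theorem nccr} is an application of their obstruction. Step~(3) is a device used by Tabuada and Van den Bergh in their study of Azumaya algebras~\cite{TVdB}.

Stafford and Van den Bergh proved that an NCCR forces rational singularities~\cite{SVdB}. Dao found complete intersections with a crepant resolution but no NCCR~\cite{Dao}. Dao, Iyama, Takahashi and Vial showed that a noncommutative resolution imposes finiteness conditions on the Grothendieck group, and deduced rationality for certain graded isolated singularities~\cite{DITV}. For cones, rationality is the case $p=0$ of~\eqref{equation vanishing}. By Theorem~\ref{theorem nccr}(i), our examples are rational and have finitely generated Grothendieck groups.

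Ballard and Favero expressed the global dimension of the algebra of a given tilting object~$T$ in terms of $\RHom(T,T\otimes\omega_Y^{-1})$~\cite{BF}. Our bound is independent of~$T$, and uses the Hochschild--Serre invariants studied by Belmans, Fu and Krug~\cite{BFK}. On the positive side, Bakhtary proves that a Fano threefold has a tilting bundle exactly when $b_3=0$~\cite{Bak}. Recent constructions of NCCRs from tilting bundles on total spaces are given by Hanihara and Nakajima~\cite{HN}.

\begin{structure}
Example~\ref{ex fermat} is discussed informally in \S\ref{section example}, and \S\ref{section preliminaries} collects the results that we quote. The geometry of the examples is worked out in \S\ref{section constructions}. Theorem~\ref{theorem vanishing}, Corollary~\ref{corollary cones} and Theorem~\ref{theorem helix} are completed in \S\ref{section vanishing}, and Theorem~\ref{theorem nccr} in \S\ref{section singularities}.
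\end{structure}

\begin{conventions}
We work over~$\bC$, varieties are irreducible, and modules are right modules. We write $\Perf$ for the dg category of perfect complexes, and $D(Y)$ for the bounded derived category of coherent sheaves. Functors between dg categories are quasi-functors. Complexes are graded cohomologically, so that $\HH_i$ lies in degree~$-i$.
\end{conventions}

\section{Sevenfold example}\label{section example}

The two halves of Theorem~\ref{theorem helix} come from the two projections of~$Y$. We illustrate this for Example~\ref{ex fermat}.

The projection to the $x$-coordinates is a $\bP^3$-bundle over~$\bP^4$. It gives a full strong exceptional collection of $20$ line bundles,
\[
\cO_Y(i+4j,\,j),\qquad 0\leq i\leq4,\quad 0\leq j\leq3.
\]
The bundle is equivariant for the torus action $x_i\mapsto t_ix_i$, $y_i\mapsto t_i^{-4}y_i$. The fixed points on~$Y$ are the $20$ pairs of coordinate points $(e_i,e_j)$ with $i\neq j$.

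The projection to the $y$-coordinates has quartic threefolds as fibres. A smooth fibre~$Z$ has $h^{1,2}(Z)=30$, although $Y$ has no odd cohomology. After twisting by $\omega_Y^{-1}=\cO_Y(1,4)$, the fibres do contribute. The conormal sequence gives
\[
H^2\big(Z,\Omega_Z^1(1)\big)\cong H^3\big(Z,\cO_Z(-3)\big)\cong H^4\big(\bP^4,\cO(-7)\big),
\]
a space of dimension~$15$. As $Z$ varies, these spaces form the bundle $\cO(2)^{\oplus15}$ on the second~$\bP^4$. Its sections account for
\[
\dim H^2(Y,\Omega_Y^1\otimes\omega_Y^{-1})=225,
\]
which is a case of Proposition~\ref{proposition forms} below.

\section{Preliminaries}\label{section preliminaries}

\subsection{Hochschild homology}\label{section hochschild}

Hochschild homology is taken over~$\bC$. It is Morita invariant, functorial for quasi-functors, and additive on exact triangles of quasi-functors~\cite{Kel1}. For an ordinary $\bC$-algebra~$\Lambda$, we therefore have
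\begin{equation}\label{equation connective}
\HH_i(\Perf\Lambda)=\HH_i(\Lambda)=0\qquad\text{for $i<0$.}
\end{equation}

Let $S$ be a quasi-compact separated $\bC$-scheme, not necessarily of finite type. Write $\HH_i(S)=\HH_i(\Perf S)$, and let $\cC_S$ be the sheafified Hochschild complex. By \cite[Section~5]{Kel2} there is an isomorphism
\[
\HH_i(S)\cong H^{-i}(S,\cC_S),
\]
compatible with pullback. Suppose that $\delta\colon\cO_S\to\cN$ is a $\bC$-linear derivation, with $\cN$ locally free of finite rank. The formula
\[
a_0\otimes\dots\otimes a_p\longmapsto\tfrac1{p!}\,a_0\,\delta a_1\wedge\dots\wedge\delta a_p
\]
defines a map of complexes $\cC_S\to\bigoplus_p(\bigwedge^p\cN)[p]$, and hence a map
\begin{equation}\label{equation hkr}
\varepsilon_\delta\colon\HH_i(S)\longrightarrow\bigoplus_{p-q=i}H^q\big(S,{\textstyle\bigwedge^p}\cN\big).
\end{equation}
If $S$ is a smooth variety and $\delta$ is the universal derivation~$\mathrm{d}$, this is the Hochschild--Kostant--Rosenberg isomorphism.

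\begin{lemma}\label{lemma invertible}
Let $S$ be a connected noetherian quasi-affine $\bC$-scheme of finite dimension, and $E$ a perfect complex of rank $\rho\neq0$ on~$S$. Then $-\Lotimes E$ acts invertibly on each $\HH_i(S)$.
\end{lemma}

\begin{proof}
By additivity, tensor product makes $\HH_i(S)$ a module over the ring~$K_0(S)$. Classes of rank zero in $K_0(S)$ are nilpotent \cite[Expos\'e~VI, Section~6]{SGA6}. So $E$ acts on the complex vector space $\HH_i(S)$ as $\rho$ plus a nilpotent operator.
\end{proof}

\subsection{The inverse Serre functor}\label{section serre}

Let $Y$ be a smooth projective variety of dimension~$d$. Let $T\in D(Y)$ be a tilting object, that is, a classical generator with $\Hom(T,T[s])=0$ for $s\neq0$. Then $A=\End(T)$ has finite global dimension, and $\RHom(T,-)$ is an equivalence $\Perf Y\simeq\Perf A$ of dg categories. Put
\[
A^e=A^{\mathrm{op}}\otimes A\qquad\text{and}\qquad A^!=\RHom_{A^e}(A,A^e).
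\]
The projective dimension of $A$ over $A^e$ equals $\gldim A$ \cite[Section~1.5]{Hap}. As it is finite, we have
\begin{equation}\label{equation gldim}
\gldim A=\max\{\,s\mid H^s(A^!)\neq0\,\}.
\end{equation}
The bimodule $A^!$ represents the inverse Serre functor, which on~$Y$ is $-\otimes\omega_Y^{-1}[-d]$. In particular,
\begin{equation}\label{equation inverse serre}
A^!\simeq\RHom(T,T\otimes\omega_Y^{-1})[-d].
\end{equation}
Hochschild homology with coefficients in the inverse Serre functor is Morita invariant, and has a Hochschild--Kostant--Rosenberg decomposition: see~\cite{BFK}. Explicitly, with $\Delta$ the diagonal of~$Y$,
\begin{equation}\label{equation twisted hkr}
\begin{split}
A\Lotimes_{A^e}A^!&\simeq\RGamma\big(Y,\mathbf{L}\Delta^*\Delta_*\omega_Y^{-1}\big)[-d]\\
&\simeq\bigoplus_p\RGamma\big(Y,\Omega_Y^p\otimes\omega_Y^{-1}\big)[p-d].
\end{split}
\end{equation}

\subsection{Cones}\label{section cone notation}

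Let $L$ be an ample line bundle on a smooth projective variety~$Y$ of positive dimension. We set
\[
R=\bigoplus_{k\geq0}H^0(Y,L^k),\qquad X=\Spec_Y\bigoplus_{k\geq0}L^k,\qquad U=\Spec_Y\bigoplus_{k\in\bZ}L^k.
\]
Then $R$ is a normal domain of finite type, and $X\to\Spec R$ is a projective resolution. It contracts the zero section to the vertex, and identifies $U$ with the complement of the vertex.

\section{Fano constructions}\label{section constructions}

In this section $Y$ is as in Example~\ref{ex general}. We write $P=\bP^n\times\bP^m$, and $\pi\colon Y\to\bP^n$ for the first projection.

\subsection{Geometry} The equation of $Y$ has the form
\[
y_0f_0(x)+\dots+y_mf_m(x)=0
\]
for forms $f_i$ of degree~$n$. Being a smooth ample divisor, $Y$ is irreducible. By adjunction
\[
\omega_Y^{-1}=\cO_Y(1,m),
\]
so $Y$ is Fano. Let $B\subset\bP^n$ be the common zero scheme of the~$f_i$.

\begin{lemma}\label{lemma base}
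If $m=n-1$, then $B$ consists of $n^n$ reduced points. If $m\geq n$, then $B$ is empty, $\pi$ is the projectivization of a vector bundle of rank~$m$, and $Y$ is paved by affine spaces.
\end{lemma}

\begin{proof}
Take $x\in B$. For every $y\in\bP^m$ the point $(x,y)$ lies on~$Y$, and the differential of the equation there is $\sum y_i\,\mathrm{d}f_i(x)$. Since $Y$ is smooth, the $m+1$ covectors $\mathrm{d}f_i(x)$ are linearly independent. For $m=n-1$ this gives the first claim, by B\'ezout's theorem.

For $m\geq n$ it is impossible, so $B$ is empty. Then $Y$ is the bundle of lines in the kernel of the surjection $(f_0,\dots,f_m)\colon\cO^{m+1}\to\cO(n)$. This kernel is trivial on each standard cell $\mathbb{A}^i$ of~$\bP^n$, by the Quillen--Suslin theorem. The preimage of the cell is therefore $\mathbb{A}^i\times\bP^{m-1}$, which yields the paving.
\end{proof}

\subsection{Exceptional collections}\label{section collections} For $x\in B$, let $F_x=\{x\}\times\bP^m\subset Y$.

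\begin{proposition}\label{proposition collection}
Take the line bundles
\[
\cO_Y(i+nj,\,j),\qquad 0\leq i\leq n,\quad 0\leq j\leq m-1,
\]
ordered first by $j$ and then by~$i$, followed by the sheaves $\cO_{F_x}(m-1)$ for $x\in B$. These form a full strong exceptional collection on~$Y$.
\end{proposition}

\begin{proof}
The derived pullback $\pi^*$ is fully faithful, and there is a semiorthogonal decomposition
\[
D(Y)=\big\langle\,\{\cO_{F_x}(-1)\}_{x\in B},\ \pi^*D(\bP^n),\ \dots,\ \pi^*D(\bP^n)\otimes\cO_Y(0,m-1)\,\big\rangle
\]
in which the sheaves $\cO_{F_x}(-1)$ are exceptional and mutually orthogonal. For $m\geq n$ this is Orlov's projective bundle formula \cite[Theorem~2.6]{Orl1}. For $m=n-1$ it is \cite[Proposition~2.10]{Orl2}, applied to the regular section $(f_0,\dots,f_m)$ of $\cO(n)^{\oplus n}$.

By Serre duality we may move the first block to the right-hand end, tensoring it with~$\omega_Y^{-1}$. This replaces $\cO_{F_x}(-1)$ by $\cO_{F_x}(m-1)$. Taking a twist of Beilinson's collection in each copy of $D(\bP^n)$, we see that the stated collection is full and exceptional.

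It remains to check strongness between different blocks. For line bundles indexed by $(i,j)$ and $(i',j')$ with $j<j'$, the relevant groups are $H^*(Y,\cO_Y(a,b))$ with
\[
b=j'-j\geq1\qquad\text{and}\qquad a=i'-i+nb\geq0.
\]
In the exact sequence
\[
0\to\cO_P(a-n,b-1)\to\cO_P(a,b)\to\cO_Y(a,b)\to0
\]
the first two terms have no higher cohomology, so neither does the third. Finally, morphisms from $\cO_Y(i+nj,j)$ to shifts of $\cO_{F_x}(m-1)$ are given by $H^*(\bP^m,\cO(m-1-j))$, which lies in degree zero.
\end{proof}

Together with Lemma~\ref{lemma base}, this proves Theorem~\ref{theorem helix}(i).

\subsection{Twisted forms}

\begin{proposition}\label{proposition forms}
We have
\[
H^{n-2}\big(Y,\Omega_Y^1\otimes\omega_Y^{-1}\big)\cong H^n\big(\bP^n,\cO(1-2n)\big)\otimes H^0\big(\bP^m,\cO(m-2)\big).
\]
This space has dimension $\binom{2n-2}{n}\binom{2m-2}{m}$, and in particular is nonzero.
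\end{proposition}

\begin{proof}
Twisting the conormal sequence by $\omega_Y^{-1}$ gives
\begin{equation}\label{equation conormal}
0\to\cO_Y(1-n,m-1)\to\Omega_P^1(1,m)|_Y\to\Omega_Y^1\otimes\omega_Y^{-1}\to0.
\end{equation}
We first show that the middle term has no higher cohomology. It is the cokernel of an injection $\Omega_P^1(1-n,m-1)\to\Omega_P^1(1,m)$, and in general
\[
\Omega_P^1(a,b)=\big(\Omega^1_{\bP^n}(a)\boxtimes\cO(b)\big)\oplus\big(\cO(a)\boxtimes\Omega^1_{\bP^m}(b)\big).
\]
On $\bP^n$, the bundles $\cO(-n)$ and $\cO(1-n)$ have no cohomology in any degree. By the Euler sequence
\[
0\to\Omega^1_{\bP^n}(1-n)\to\cO(-n)^{\oplus n+1}\to\cO(1-n)\to0,
\]
the same holds for $\Omega^1_{\bP^n}(1-n)$. The K\"unneth formula then shows that $\Omega_P^1(1-n,m-1)$ has no cohomology. Positive twists of $\cO$ and $\Omega^1$ on a projective space have no higher cohomology, so $\Omega_P^1(1,m)$ has none either. This proves the claim.

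Since $n-2\geq1$, the sequence~\eqref{equation conormal} now gives
\[
H^{n-2}\big(Y,\Omega_Y^1\otimes\omega_Y^{-1}\big)\cong H^{n-1}\big(Y,\cO_Y(1-n,m-1)\big).
\]
To calculate the right-hand side, we use
\[
0\to\cO_P(1-2n,m-2)\to\cO_P(1-n,m-1)\to\cO_Y(1-n,m-1)\to0.
\]
The middle term has no cohomology, so we obtain $H^n(P,\cO_P(1-2n,m-2))$. As $m\geq3$, the K\"unneth formula gives the statement. The first factor is dual to $H^0(\bP^n,\cO(n-2))$, which gives the dimension.
\end{proof}

\section{Vanishing theorems}\label{section vanishing}

\subsection{Proof for resolutions}\label{section resolutions}

We prove Theorem~\ref{theorem vanishing}. Let $\Lambda$ be a weak resolution of~$R'$, of rank $\rho>0$. Write $f'\colon X'\to\Spec R'$ and $U'\subset\Spec R'$ for the base changes of $f$ and~$U$, and let
\[
v\colon X'\to X\qquad\text{and}\qquad u\colon U'\to U\subset X
\]
be the natural maps. Since $R$ is normal and excellent, $R'$ is a normal domain and $R\to R'$ is a regular homomorphism. Thus $U'$ is a nonempty regular integral scheme, quasi-affine and of finite dimension. The morphism $f'$ is proper, and is an isomorphism over~$U'$.

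\begin{lemma}\label{lemma factorization}
Let $E$ be the restriction to $U'$ of the coherent sheaf defined by the $R'$-module~$\Lambda$. The functor
\[
\Perf X\to\Perf U',\qquad F\mapsto u^*F\Lotimes E
\]
factors through $\Perf\Lambda$.
\end{lemma}

\begin{proof}
Let $\cA=\cO_{X'}\otimes_{R'}\Lambda$, where the tensor product is underived. This is a coherent sheaf on~$X'$ with a commuting right action of~$\Lambda$, and the two resulting actions of~$R'$ agree. Put
\[
\Phi(F)=\RGamma\big(X',v^*F\Lotimes_{\cO_{X'}}\cA\big).
\]
This is a complex of $\Lambda$-modules. Its cohomology is bounded and finitely generated, because $F$ is perfect and $f'$ is proper. The ring $\Lambda$ is noetherian of finite global dimension, so $\Phi(F)$ lies in $\Perf\Lambda$.

For $N\in\Perf\Lambda$, let $\Psi(N)$ be the restriction to~$U'$ of the underlying complex of $R'$-modules. It has bounded coherent cohomology, and is therefore perfect since $U'$ is regular. As $f'$ is an isomorphism over~$U'$, we have natural isomorphisms
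\[
\Psi\Phi(F)\simeq\mathbf{R}f'_*\big(v^*F\Lotimes\cA\big)\big|_{U'}\simeq u^*F\Lotimes E.\qedhere
\]
\end{proof}

\begin{lemma}\label{lemma zero}
The map $u^*\colon\HH_i(X)\to\HH_i(U')$ is zero for $i<0$.
\end{lemma}

\begin{proof}
By Lemma~\ref{lemma factorization} and~\eqref{equation connective}, it becomes zero after composition with the action of~$E$. That action is invertible by Lemma~\ref{lemma invertible}, since $E$ has rank~$\rho$.
\end{proof}

We now translate this into differential forms. The derivation $\mathrm{d}\colon R\to\Omega^1_R$ extends to a derivation $R'\to\Omega_R^1\otimes_RR'$. For a localization this is the quotient rule. For the completion at~$\fm$ it follows by continuity, since $\mathrm{d}(\fm^{k+1})\subset\fm^k\Omega_R^1$. Sheafifying and restricting to~$U'$, we obtain a derivation
\[
\delta\colon\cO_{U'}\to u^*\Omega_X^1
\]
compatible with the universal derivation of~$X$. By flat base change,
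\[
H^q\big(U',u^*\Omega_X^p\big)=H^q(U,\Omega_U^p)\otimes_RR'.
\]
The maps~\eqref{equation hkr} therefore fit into a commutative square
\[
\begin{array}{ccc}
\HH_i(X)&\xrightarrow{\quad u^*\quad}&\HH_i(U')\\[4pt]
{\scriptstyle\varepsilon_{\mathrm{d}}}\big\downarrow&&\big\downarrow{\scriptstyle\varepsilon_\delta}\\[4pt]
\displaystyle\bigoplus_{p-q=i}H^q(X,\Omega_X^p)&\xrightarrow{\qquad\ \ }&\displaystyle\bigoplus_{p-q=i}H^q(U,\Omega_U^p)\otimes_RR'
\end{array}
\]
whose bottom arrow is $\alpha\mapsto\alpha|_U\otimes1$. The left arrow is an isomorphism, and the top arrow is zero for $i<0$ by Lemma~\ref{lemma zero}. Hence $\alpha|_U\otimes1=0$ for every $\alpha\in H^q(X,\Omega_X^p)$ with $q>p$. This proves Theorem~\ref{theorem vanishing}.\qed

\subsection{Proof for cones}\label{section cones}

We use the notation of Section~\ref{section cone notation}.

\begin{lemma}\label{lemma weights}
If the restriction $H^q(X,\Omega_X^p)\to H^q(U,\Omega_U^p)$ is zero for all $q>p$, then \eqref{equation vanishing} holds.
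\end{lemma}

\begin{proof}
Write $\tau$ for the projection of either $X$ or $U$ to~$Y$. The relative cotangent bundle of $U$ over~$Y$ is trivialized by $\mathrm{d}t/t$, where $t$ is a local fibre coordinate. So there is a $\bC^*$-equivariant exact sequence
\[
0\to\tau^*\Omega_Y^p\to\Omega_U^p\to\tau^*\Omega_Y^{p-1}\to0,
\]
with $\Omega_Y^{-1}=0$. Since $\tau$ is affine, the weight~$k$ part of its cohomology sequence reads
\[
H^{q-1}\big(Y,\Omega_Y^{p-1}\otimes L^k\big)\to H^q\big(Y,\Omega_Y^p\otimes L^k\big)\to H^q\big(U,\Omega_U^p\big)_k.
\]
For $k\geq0$, the middle term is a summand of $H^q(X,\tau^*\Omega_Y^p)$. The second map thus factors through the restriction from $H^q(X,\Omega_X^p)$, and vanishes when $q>p$. In that case the first map is surjective. Its source is zero if $p=0$, and the lemma follows by induction on~$p$.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{corollary cones}]
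Take $q>p$, and let $I$ be the image of the restriction map in Lemma~\ref{lemma weights}. Since $q>0$, the $R$-module $H^q(X,\Omega_X^p)$ is finitely generated and supported at the vertex, and so is~$I$. Thus $I\cong I\otimes_RR'$ for each of the three rings~$R'$ in the statement. As $R'$ is flat over~$R$, Theorem~\ref{theorem vanishing} gives $I=0$, and Lemma~\ref{lemma weights} applies.
\end{proof}

\subsection{Proof for helices}\label{section algebras}

\begin{proposition}\label{proposition gldim}
Let $Y$ be a smooth projective variety of dimension~$d$, and $A$ a finite-dimensional algebra with a $\bC$-linear exact equivalence $D^b(\operatorname{mod}A)\simeq D(Y)$. If $H^q(Y,\Omega_Y^p\otimes\omega_Y^{-1})\neq0$, then
\[
\gldim A\geq d+q-p.
\]
\end{proposition}

\begin{proof}
We may assume that $g=\gldim A$ is finite. The image of~$A$ is then a tilting object with endomorphism algebra~$A$, so Section~\ref{section serre} applies. By~\eqref{equation gldim}, the complex $A^!$ has cohomology only in degrees at most~$g$. Since $A$ lies in degree zero, the same is true of $A\Lotimes_{A^e}A^!$. By~\eqref{equation twisted hkr}, the given group is a summand of its cohomology in degree $d+q-p$.
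\end{proof}

\begin{proof}[Proof of Theorem~\ref{theorem helix}(ii)]
The inequality follows from Propositions~\ref{proposition forms} and~\ref{proposition gldim}, with $p=1$ and $q=n-2$.

Suppose that $E_1,\dots,E_N$ generates a geometric helix, and let $T=\bigoplus_{i=1}^NE_i$. Then $T$ is tilting, and $\RHom(T,T\otimes\omega_Y^{-1})$ lies in degree zero. By \eqref{equation gldim} and~\eqref{equation inverse serre}, the algebra $\End(T)$ has global dimension~$d$, contradicting the inequality.
\end{proof}

\begin{remark}
For $m\geq n$, the bound is within~$3$ of the best possible. Let $T$ be the sum of the line bundles in Proposition~\ref{proposition collection}. Then $T^\vee\otimes T\otimes\omega_Y^{-1}$ is a sum of bundles $\cO_Y(a,b)$ with $b\geq1$. These have no higher direct images under~$\pi$, and hence no cohomology above degree~$n$. So $\gldim\End(T)\leq d+n$.
\end{remark}

\section{Applications to singularities}\label{section singularities}

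We finish by proving Theorem~\ref{theorem nccr}. Take $Y$ as in Example~\ref{ex general}, and put $L=\omega_Y^{-1}$ in Section~\ref{section cone notation}, so that $X=\Tot\omega_Y$.

\subsection{The commutative resolution} The canonical bundle of~$X$ is trivial. Kodaira vanishing gives
\[
H^q(X,\cO_X)=\bigoplus_{k\geq0}H^q(Y,\omega_Y^{-k})=0\qquad\text{for $q>0$.}
\]
So $R$ has rational singularities. It is therefore Cohen--Macaulay, with canonical module $H^0(X,\omega_X)\cong R$. Hence $R$ is Gorenstein and the resolution is crepant. The singularity is isolated because $U$ is smooth.

The group $K_0(X)\cong K_0(Y)$ is finitely generated by Proposition~\ref{proposition collection}, and it surjects onto $K_0(U)=G_0(U)$. The localization sequence
\[
\bZ=G_0(R/\fm)\to G_0(R)\to G_0(U)\to0
\]
then shows that $G_0(R)$ is finitely generated. This proves part~(i).

\subsection{Noncommutative resolutions} By Proposition~\ref{proposition forms}, the vanishing~\eqref{equation vanishing} fails for $(p,q,k)=(1,n-2,1)$. Corollary~\ref{corollary cones} thus shows that none of $R$, $R_\fm$ and $\widehat{R}_\fm$ has a weak resolution.

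If $X$ had a tilting object, then $\Perf X$ would be equivalent to the perfect complexes over an ordinary algebra. By \eqref{equation connective} and~\eqref{equation hkr}, we would have $H^q(X,\Omega_X^p)=0$ for $q>p$, as in~\cite{BH}. Lemma~\ref{lemma weights} would then give~\eqref{equation vanishing}, a contradiction. This proves part~(ii).\qed

\begin{remark}
Any finite extension domain of~$R$ also has no weak resolution, since such an algebra would be a weak resolution of~$R$.
\end{remark}

\begin{remark}
Besides toric varieties, flag varieties satisfy~\eqref{equation vanishing}, by a theorem of Broer~\cite{Bro}. We do not know whether this condition is the only obstruction, and so we end with a refinement of the Questions.
\end{remark}

\begin{question}
Let $Y$ be a smooth Fano variety with a full exceptional collection, and suppose that \eqref{equation vanishing} holds for $L=\omega_Y^{-1}$. Does the anticanonical ring of~$Y$ have an NCCR?
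\end{question}

\end{document}
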